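\documentclass[12pt]{amsart}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem*{thma}{Theorem A}
\newtheorem*{thmb}{Theorem B}
\newtheorem*{thmc}{Theorem C}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{define}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\AAA}{\mathbb{A}}
\newcommand{\LL}{\Lambda}
\newcommand{\oo}{\mathcal{O}}
\newcommand{\ooo}{\mathfrak{O}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\Gh}{\widehat{\Gamma}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\bb}{\mathfrak{b}}
\newcommand{\dd}{\mathfrak{d}}
\newcommand{\Nm}{\mathrm{N}}
\newcommand{\half}{\tfrac12}
\newcommand{\Sha}{\mathrm{Sha}}

\begin{document}
\title[Rohrlich's theorem for CM fields]{On Rohrlich's anticyclotomic theorem for CM fields\\ at supersingular and ordinary primes}
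\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda$ be a self-dual Hecke character of a CM field of degree $2g$. We prove that the $L$-function of $\lambda\chi$ has a multiple zero at the centre for only $O(p^{gn/2})$ of the $p^{gn}$ characters $\chi$ of the $n$th layer of the anticyclotomic $\ZZ_p^g$-extension. We also prove that this exponent is best possible for every even $g$. The prime $p$ may be ordinary, or supersingular and totally split in the real subfield. As a consequence we determine, with a square-root error term, the growth of the Mordell--Weil rank of a CM elliptic curve over a totally real field. The results are unconditional.
\end{abstract}

\maketitle

\section{Introduction}
Let $F$ be a CM field of degree $2g$ with maximal real subfield $F^+$. Let $\lambda$ be a self-dual Hecke character of $F$, for example the character of a CM elliptic curve $E/F^+$. A twist of $\lambda$ by a character $\chi$ of the anticyclotomic $\ZZ_p^g$-extension is again self-dual, so its root number fixes the parity of the order of $L(s,\lambda\chi)$ at the centre. We call $\chi$ \emph{exceptional} if this order is at least two. The growth of $E$ in the tower is dictated by root numbers, up to the contribution of the exceptional characters.

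When $g=1$, Rohrlich \cite{Roh}, following Greenberg \cite{Gre83}, proved that there are finitely many exceptional characters; see \cite{Jia} for arbitrary class number. Much less is known when $g>1$. Under Katz's $p$-ordinary condition, the theorems of Hida \cite{Hid} and Hsieh \cite{Hsi} for root number $+1$, and of Burungale--Disegni \cite{BD} for root number $-1$, show under their hypotheses that the relevant $p$-adic $L$-function or its derivative is non-zero. This confines the exceptional characters to a hypersurface and bounds their number in the $n$th layer by $O(p^{(g-1)n})$. Towers ramified at a single prime of $F^+$ are studied in \cite{CV} and \cite{BHTY}.

B\"uy\"ukboduk \cite{Buy} developed the Iwasawa theory of $E/F^+$ at supersingular primes that split completely in $F^+$. His applications to the Birch and Swinnerton-Dyer conjecture depend on the Rubin--Stark and Leopoldt conjectures, on a conjectural reciprocity law, and on a conjectural non-vanishing theorem of Rohrlich type in the cyclotomic tower.

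This article determines the general form of Rohrlich's theorem in the anticyclotomic tower, both in the setting of \cite{Buy} and at ordinary primes. We show that
\begin{itemize}
\item the exceptional characters fill at most half of the dimensions of the tower (Theorem A);
\item they can fill exactly half, so that finiteness fails in general (Theorem B);
\item the rank of $E$ is given by root numbers, up to a square-root error (Theorem C).
\end{itemize}

\subsection*{Notation}
Let $\eta$ be the quadratic character of $F/F^+$. A \emph{self-dual character} is a unitary Hecke character $\lambda$ of $F$ with $\lambda|_{\AAA_{F^+}^\times}=\eta$ and archimedean components $(z/|z|)^{\pm1}$. Its $L$-function has centre $\half$ and root number $W(\lambda)=\pm1$. Let $M_\lambda$ be the number field generated by the values $\lambda(\mathfrak a)\Nm\mathfrak a^{1/2}$. Fix embeddings of $\overline\QQ$ into $\mathbb C$ and $\overline\QQ_p$. We impose the following hypotheses.
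\begin{itemize}
\item[\textbf{(H1)}] The prime $p$ is odd and unramified in $F$ and in $M_\lambda$, and $\lambda$ is unramified above $p$.
\item[\textbf{(H2)}] Each prime $v\mid p$ of $F^+$ either is inert in $F$ and has $F_v^+=\QQ_p$, or splits in $F$ and has a factor $\mathfrak v$ with $\lambda(\mathfrak v)\Nm\mathfrak v^{1/2}$ a $p$-adic unit.
\end{itemize}
Suppose $E/F^+$ has CM by an order in $K$ and $F=F^+K$. Let $p$ be an odd prime of good reduction that is unramified in $F$. Then the character $\psi$ of $E$ satisfies these hypotheses if $p$ splits in $K$, and also if $p$ is inert in $K$ and splits completely in $F^+$.

Let $\Gamma\cong\ZZ_p^g$ be the Galois group of the anticyclotomic $\ZZ_p^g$-extension of $F$, and let $F_n$ be the fixed field of $\Gamma^{p^n}$. Write $\Gh\cong(\QQ_p/\ZZ_p)^g$ for the group of finite order characters of $\Gamma$. A \emph{flat of dimension $e$} is a coset in $\Gh$ of a subgroup isomorphic to $(\QQ_p/\ZZ_p)^e$.

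\subsection*{Statements of the results}
\begin{thma}[Theorem \ref{thm:main}]
Assume \textup{(H1)} and \textup{(H2)}. The characters $\chi\in\Gh$ with $\mathrm{ord}_{s=1/2}L(s,\lambda\chi)\geq2$ lie on finitely many flats of dimension at most $g/2$. In particular,
$$\mathrm{ord}_{s=1/2}L(s,\lambda\chi)=\frac{1-W(\lambda\chi)}2$$
for all but $O(p^{\lfloor g/2\rfloor n})$ of the $p^{gn}$ characters of $\mathrm{Gal}(F_n/F)$.
\end{thma}

For $g=1$ this is Rohrlich's finiteness statement. In general it gives generic non-vanishing, of the central value or of the central derivative, along \emph{every} anticyclotomic $\ZZ_p^e$-extension with $e>g/2$, whatever its position in the tower. To our knowledge, no bound beyond codimension one was known for the full tower. The threshold cannot be lowered.

\begin{thmb}[Theorem \ref{thm:sharp}]
Let $E/\QQ$ be a CM elliptic curve, $p$ an odd prime of good supersingular reduction, and $g$ an even integer. There is a totally real field $F^+$ of degree $g$, in which $p$ splits completely, such that $E/F^+$ has $\gg p^{gn/2}$ exceptional characters of $\mathrm{Gal}(F_n/F)$ for all large $n$.
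\end{thmb}

\begin{thmc}[Theorem \ref{thm:rank}]
Let $E/F^+$ have CM by an order in $K$, and let $p$ be an odd prime of good reduction, unramified in $F=F^+K$. Suppose that $p$ is inert in $K$ and splits completely in $F^+$, or that $p$ splits in $K$ and $g$ is odd. Then
\begin{align*}
\mathrm{rank}\,E(F_n)&=\sum_{\chi\in\Gh[p^n]}\bigl(1-W(\psi\chi)\bigr)+O(p^{\lfloor g/2\rfloor n}),\\
\mathrm{corank}_{\ZZ_p}\Sha(E/F_n)[p^\infty]&=O(p^{\lfloor g/2\rfloor n}).
\end{align*}
In the supersingular case, if $p$ does not divide the class number of $F$, the sum equals
$$p^{gn}-W(\psi)\left(\frac{2p-(p-1)(-p)^n}{p+1}\right)^g.$$
\end{thmc}

\begin{rem}
We do not prove the cyclotomic non-vanishing conjecture of \cite{Buy}. The cyclotomic family is too small for the moments used here. We also do not treat inert primes of higher degree, and we do not claim that the exponent in Theorem A is optimal for odd $g>1$.
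\end{rem}

\subsection*{Overview of the methods and layout of the paper}
The proof plays a $p$-adic statement against an archimedean one. In Section \ref{sec:measures} we show that a $p$-adic measure separates any good character from the exceptional characters of the same type. By a theorem of Monsky, the zeros of a measure form a union of flats. It is therefore enough to find good characters on each flat of dimension greater than $g/2$. We do so in Section \ref{sec:moments} by evaluating a mollified first moment over the flat. The key estimate is Lemma \ref{lem:count}, which bounds the number of small ideals in the kernel of a flat, uniformly in the flat. Section \ref{sec:proofs} combines the two statements, and Section \ref{sec:applications} gives the arithmetic application.

Several ingredients are borrowed. Averaging over a family and separating ideals by a congruence go back to \cite{Gre83,Roh}. Mollified averages over Galois orbits appear in \cite{Chi}. The use of $p$-adic analyticity to strengthen an average is due to Greenberg \cite{Gre85}; see also \cite{VO}. The signed measures follow Pollack \cite{Pol} and Darmon--Iovita \cite{DI}. Pairing $\lambda$ with an auxiliary character of opposite sign is a device of \cite{BDP} and \cite{BD}.

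\subsection{Further notation}
A \emph{ring class character} is a finite order character of $\AAA_F^\times/F^\times\AAA_{F^+}^\times$. We view the elements of $\Gh$ as ring class characters. For $v\mid p$ and $m\geq0$, put $U_v^m=(\oo_{F^+,v}+p^m\oo_{F,v})^\times$. Let $I_v\cong\ZZ_p^{[F_v^+:\QQ_p]}$ be the image of $U_v^0$ in $\Gamma$. For $m\geq1$ the image of $U_v^m$ is $I_v^{p^{m-1}}$. By class field theory, $\prod_vI_v\to\Gamma$ is injective with finite cokernel, and it is bijective if $p$ does not divide the class number of $F$.

We write $n_v(\xi)$ for the conductor exponent of a ring class character $\xi$ at $v$. For $\chi\in\Gh$, either $n_v(\chi)=0$, or $n_v(\chi)\geq2$ and $\chi|_{I_v}$ has order $p^{n_v(\chi)-1}$.

For a self-dual character $\mu$, let $\theta(\mu)$ be its automorphic induction to $\mathrm{GL}_2(\AAA_{F^+})$. It is cuspidal of parallel weight two, with trivial central character.

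\section{Root numbers and flats}
\subsection{Root numbers}
\begin{lemma}\label{lem:root}
Let $\xi$ be a ring class character of odd order, and suppose that $\lambda$ is unramified wherever $\xi$ is ramified. Then
$$W(\lambda\xi)=W(\lambda)\prod_{v\text{ inert}}(-1)^{n_v(\xi)}.$$
\end{lemma}
\begin{proof}
We compare local root numbers, using an additive character that factors through the trace to $F^+$.

At a split prime, $\lambda\xi$ has components $(\kappa,\kappa^{-1})$. The local root number is $\kappa(-1)$, and $\xi$ does not affect it because its order is odd.

At a non-split place where $\xi$ is unramified, its component has order at most two, so it is trivial. This covers the archimedean places. It also covers the primes ramified in $F/F^+$, because $\lambda$ is ramified there.

At the remaining primes $v$ is inert, and $\lambda_v$ is the unramified quadratic character. The local root number is then multiplied by $(-1)^{n_v(\xi)}$ times the root number of $\xi_v$. The latter is $\xi_v(\delta)$ for an element $\delta$ of trace zero \cite{FQ}. It equals $1$, since $\delta^2\in F_v^+$ and $\xi$ has odd order.
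\end{proof}

\begin{define}
The \emph{type} of $\chi\in\Gh$ consists of the set $J$ of primes $v\mid p$ with $n_v(\chi)>0$, together with the parities of $n_v(\chi)$ at the inert primes in $J$.
\end{define}

There are finitely many types, and $\chi$ and $\chi^{-1}$ have the same type. By Lemma \ref{lem:root}, $W(\lambda\chi)$ depends only on the type of $\chi$.

\begin{lemma}\label{lem:aux}
There is a ring class character $\nu$ of order prime to $p$, unramified above $p$, such that $W(\lambda\nu^{-2}\chi)=-W(\lambda\chi)$ for all $\chi\in\Gh$.
\end{lemma}
\begin{proof}
Choose an odd prime $\ell\neq p$ that does not divide the number of roots of unity in $F$. Choose a prime $w$ of $F^+$, prime to $p$ and to the conductor of $\lambda$, whose Frobenius in $F(\mu_\ell)/F^+$ is complex conjugation. Then $w$ is inert, and $\ell$ divides the order $\Nm w+1$ of $(\oo_F/w)^\times/(\oo_{F^+}/w)^\times$.

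The kernel of the map from this group to the ring class group of conductor $w$ comes from elements $x\in F^\times$ with $x/\bar x$ a root of unity. Its order is therefore prime to $\ell$. Hence there is a character $\nu$ of $\ell$-power order and conductor $w$. Now apply Lemma \ref{lem:root}.
\end{proof}

\begin{lemma}\label{lem:galois}
Assume \textup{(H1)}. If $L(\half,\lambda\chi)\neq0$, then $L(\half,\lambda\chi^{-1})\neq0$.
\end{lemma}
\begin{proof}
Since $M_\lambda$ is unramified at $p$, some automorphism of $\mathbb C$ fixes $M_\lambda$ and inverts the $p$-power roots of unity. It carries $\theta(\lambda\chi)$ to $\theta(\lambda\chi^{-1})$. By Shimura's algebraicity theorem \cite{Shi}, the vanishing of a critical value of a Hilbert newform is invariant under conjugation.
\end{proof}

\subsection{Flats}
Call a subset of $\Gh$ \emph{closed} if it is a finite union of flats. This defines a noetherian topology, whose irreducible closed sets are the flats. A flat of dimension $e$ contains at most $p^{en}$ elements of $\Gh[p^n]$. We use the following theorem from \cite[\S2]{Mon}.

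\begin{thm}[Monsky]\label{thm:monsky}
For $\mathcal L\in\ZZ_p[[\Gamma]]$, the set $\{\chi\in\Gh:\chi(\mathcal L)=0\}$ is closed.
\end{thm}

\section{First moments over a flat}\label{sec:moments}
The purpose of this section is to prove the following result.

\begin{prop}\label{prop:dense}
Assume \textup{(H1)}. Let $C$ be a flat of dimension $e>g/2$, and let $\tau$ be a type whose characters are dense in $C$. Then the non-exceptional characters of type $\tau$ are dense in $C$.
\end{prop}

Write $C=\chi_0\hh$ with $\hh\cong(\QQ_p/\ZZ_p)^e$, and let $J$ be the set of primes belonging to $\tau$. The characters of $C$ unramified at a prime $v\notin J$ form a closed set containing a dense one. So $\chi_0$ and all elements of $\hh$ are unramified outside $J$. Implied constants below may depend on $F$, $\lambda$, $p$ and $C$.

\subsection{Primitive ideals}
Consider the primes $\mathfrak w$ of $F$ that are split over $F^+$, prime to the conductor of $\lambda$, and not above $J$. Call a product of such primes \emph{primitive} if it contains no conjugate pair. The primitive ideals represent the group generated by these primes modulo ideals of $F^+$. They thus form a free abelian group $\PP$, in which $\bar{\mathfrak w}=\mathfrak w^{-1}$. The elements of $\hh$ define characters of $\PP$. Put
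$$\PP_k=\{\bb\in\PP:h(\bb)=1\text{ for all }h\in\hh[p^k]\},\qquad\PP_\infty=\bigcap_k\PP_k.$$

\begin{lemma}\label{lem:count}
Uniformly in $k\geq1$, in $Y\geq1$ and in the coset, a coset of $\PP_k$ contains
$$\ll Y^{1-e/g}+Yp^{-ek}$$
primitive ideals of norm at most $Y$.
\end{lemma}
\begin{proof}
Let $\mathfrak m$ be the product of the primes in $J$, and let $q=\Nm_{F^+/\QQ}\mathfrak m$, so that $1<q\leq p^g$. Let $G_j$ be the ring class group of conductor $\mathfrak m^j$, taken modulo the ideals of $F^+$. Its order is $\ll q^j$.

Suppose that two primitive ideals $\bb,\bb'$ have the same class in $G_j$. Then $\bb\bar\bb'=\alpha\mathfrak n\oo_F$, where $\mathfrak n$ is a fractional ideal of $F^+$ prime to $\mathfrak m$, and $\alpha\equiv\bar\alpha\pmod{\mathfrak m^j}$. Hence $\alpha-\bar\alpha\in\mathfrak m^j\mathfrak n^{-1}\oo_F$. As $F$ is a CM field, $|\sigma(\alpha-\bar\alpha)|\leq2|\sigma\alpha|$ for every complex embedding $\sigma$. If $\alpha\neq\bar\alpha$, taking norms gives
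$$q^{2j}\leq4^g\,\Nm\bb\,\Nm\bb'.$$
If $\alpha=\bar\alpha$, then $\bb=\bb'$. So the primitive ideals of norm less than $2^{-g}q^j$ have distinct classes in $G_j$.

Take $j$ minimal with $2^{-g}q^j>Y$. Then $q^j\ll Y$ and $p^j\geq Y^{1/g}$. Put $i=\min(k,j-1)$. The $p^{ei}$ elements of $\hh[p^i]$ are characters of $G_j$, and they are constant on our coset. The coset therefore meets at most $|G_j|p^{-ei}\ll Yp^{-ei}$ classes, which gives the bound.
\end{proof}

\subsection{Proof of Proposition \ref{prop:dense}}
Let $Z\subset C$ be a finite union of smaller flats. We must find a non-exceptional character of type $\tau$ in $C\setminus Z$.

\smallskip\noindent\emph{Step 1: the family.}
Each flat in $Z$ lies in a level set $\{\chi:\chi(\gamma)=\zeta\}$, for some $\gamma\in\Gamma$ on which $\hh$ is non-trivial. List the closed subgroups generated by these elements $\gamma$, together with those $I_v$ on which $\hh$ is non-trivial.

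The elements of $\hh$ whose restriction to a listed subgroup has order below a given bound form a finite union of smaller flats. By density, we may choose $h_*\in\hh$ such that $\chi_0h_*$ has type $\tau$, and such that the order of $h_*$ on each listed subgroup exceeds the orders of $\chi_0$ and of all the $\zeta$. For even $k\geq2$, put
$$\mathcal X_k=\{h\in\hh:h^{p^k}=h_*\}.$$
This is a coset of $\hh[p^k]$. On each listed subgroup, the order of $h\in\mathcal X_k$ is $p^k$ times that of $h_*$. It follows that $\chi_0h$ lies outside $Z$ and has type $\tau$.

Put $\mu=\lambda\chi_0$. The characters $\mu h$ with $h\in\mathcal X_k$ have a common conductor $\mathfrak f_k$, whose support does not depend on $k$. They also have a common root number $(-1)^r$, with $r\in\{0,1\}$ independent of $k$. The quantity
$$X=(2\pi)^{-g}\sqrt{|\mathrm{disc}\,F|\,\Nm\mathfrak f_k}$$
tends to infinity with $k$, and $X\ll p^{gk}$. It suffices to show that $L^{(r)}(\half,\mu h)\neq0$ for some $k$ and some $h\in\mathcal X_k$.

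\smallskip\noindent\emph{Step 2: the approximate functional equation.}
The support of $\mathfrak f_k$ is stable under conjugation and contains the primes ramified in $F/F^+$. An ideal prime to $\mathfrak f_k$ is therefore uniquely the product of an ideal of $F^+$ and a primitive ideal. With $a(\bb)=\mu(\bb)\Nm\bb^{-1/2}$, we obtain
$$L(\half+s,\mu h)=L^*(1+2s,\eta)\sum_{\bb\in\PP}a(\bb)h(\bb)\Nm\bb^{-s},$$
where $L^*$ omits the Euler factors below $\mathfrak f_k$.

The entire function $X^s\Gamma(1+s)^gL(\half+s,\mu h)$ has parity $(-1)^r$. Integrating it against $s^{-r-1}\,ds$ gives
\begin{equation}\label{eq:afe}
L^{(r)}(\half,\mu h)=2\sum_{\bb\in\PP}a(\bb)h(\bb)\,V(\Nm\bb/X),
\end{equation}
where
$$V(y)=\frac1{2\pi i}\int_{(2)}L^*(1+2s,\eta)\Gamma(1+s)^gy^{-s}\frac{ds}{s^{r+1}}.$$
Clearly $V(y)\ll y^{-2}$. Moving the contour to $\mathrm{Re}(s)=-\frac14$ shows that
$$V(y)\sim L^*(1,\eta)(-\log y)^r\qquad\text{as }y\to0,$$
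and $L^*(1,\eta)\neq0$.

\smallskip\noindent\emph{Step 3: twisted moments.}
Put $\delta=e/g-\half>0$. Since $p^{-ek}\ll X^{-e/g}$, Lemma \ref{lem:count} and dyadic summation give, for each coset of $\PP_k$ and each $B\geq1$,
\begin{equation}\label{eq:tail}
\sum_{\substack{\bb\text{ in the coset}\\ \Nm\bb>B}}\Nm\bb^{-1/2}\,|V(\Nm\bb/X)|\ll(B^{-\delta}+X^{-\delta})(\log X)^r.
\end{equation}
Letting $k\to\infty$ in Lemma \ref{lem:count} gives likewise, for each coset of $\PP_\infty$,
\begin{equation}\label{eq:tail2}
\sum_{\substack{\bb\text{ in the coset}\\ \Nm\bb>B}}\Nm\bb^{-1/2}\ll B^{-\delta}.
\end{equation}

Fix $\dd\in\PP$. The mean of $h(\bb\dd)$ over $h\in\mathcal X_k$ has absolute value at most $1$. It vanishes unless $\bb\dd\in\PP_k$, and it equals $1$ if $\bb\dd\in\PP_\infty$. In \eqref{eq:afe}, we treat the finitely many terms with $\Nm\bb\leq B$ individually and bound the rest by \eqref{eq:tail}. Letting $k\to\infty$ and then $B\to\infty$, we find
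\begin{equation}\label{eq:moment}
\lim_{k\to\infty}\frac{1}{|\mathcal X_k|}\sum_{h\in\mathcal X_k}\frac{h(\dd)\,L^{(r)}(\half,\mu h)}{2L^*(1,\eta)(\log X)^r}=\sum_{\bb\,:\,\bb\dd\in\PP_\infty}a(\bb).
\end{equation}

\smallskip\noindent\emph{Step 4: mollification.}
We show that the right side of \eqref{eq:moment} is non-zero for some $\dd$. The formal series $\sum_\bb a(\bb)[\bb]$ is a product over the conjugate pairs $\{\mathfrak w,\bar{\mathfrak w}\}$. Write $t=[\mathfrak w]$ and $a=a(\mathfrak w)$. Then $[\bar{\mathfrak w}]=t^{-1}$ and $a(\bar{\mathfrak w})=\bar a$, so the local factor is the Poisson kernel
$$\sum_{i\geq0}a^it^i+\sum_{i\geq1}\bar a^it^{-i}.$$
Its product with the Laurent polynomial $(1-at)(1-\bar at^{-1})/(1-|a|^2)$ is $1$.

Let $\sum_\dd m(\dd)[\dd]$ be the product of these polynomials over the pairs of norm at most $z$. Multiplying by it deletes from $\sum a(\bb)[\bb]$ exactly the terms that have a prime factor of norm at most $z$. By \eqref{eq:tail2},
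$$\sum_\dd m(\dd)\sum_{\bb\,:\,\bb\dd\in\PP_\infty}a(\bb)=1+O(z^{-\delta}).$$
This is non-zero for large $z$. So \eqref{eq:moment} is non-zero for some $\dd$, and the proposition follows.\qed

\section{Signed measures}\label{sec:measures}
Throughout this section $\mu$ is a self-dual character satisfying (H1) and (H2), and $\pi=\theta(\mu)$. We fix a ring class character $\nu$ of order prime to $p$, unramified above $p$. For $\chi\in\Gh$ we have
\begin{equation}\label{eq:factor}
L(s,\pi_F\otimes\nu\chi)=L(s,\mu\nu\chi)\,L(s,\mu\nu^{-1}\chi^{-1}).
\end{equation}
Our aim is the following separation statement.

\begin{prop}\label{prop:separate}
Let $\chi^*\in\Gh$ have type $\tau$, and suppose that $L(s,\pi_F\otimes\nu\chi^*)$ has order at most one at the centre. Then there is $\mathcal L\in\ZZ_p[[\Gamma]]$ such that $\chi^*(\mathcal L)\neq0$, while $\chi(\mathcal L)=0$ for every $\chi$ of type $\tau$ for which $L(s,\pi_F\otimes\nu\chi)$ has order at least two.
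\end{prop}

Let $\ooo$ be the ring of integers of the completion of $M_\mu(\nu)$ at our fixed embedding, and put $\LL=\ooo[[\Gamma]]$. By (H1), $\ooo$ is unramified over $\ZZ_p$.

\subsection{Toric periods and Heegner points}
We recall Theorems 1.2--1.4 of \cite{YZZ}, namely the Gross--Zagier formula, the theorem of Tunnell and Saito, and Waldspurger's formula.

For $\xi=\nu\chi$, the local root numbers of $\pi_F\otimes\xi$ single out a totally definite quaternion algebra $\mathbb B$ over $\AAA_{F^+}$. At every place, the space $\mathrm{Hom}_{F_v^\times}(\pi^{\mathbb B}_v\otimes\xi_v,\mathbb C)$ has dimension one. The algebra $\mathbb B$ does not depend on $\chi$. Indeed, it is split above $p$ because $\pi$ is unramified there, it is split at the primes that split in $F$, and $\chi$ is trivial at all other places. Let $(-1)^r$, with $r\in\{0,1\}$, be the resulting global root number.
\begin{itemize}
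\item If $r=0$, then $\pi^{\mathbb B}$ is a space of functions $\varphi$ on a definite quaternion algebra over $F^+$. Let $P_\xi(\varphi)$ be the integral of $\varphi(t)\xi(t)$ over $\AAA_F^\times/F^\times\AAA_{F^+}^\times$.
\item If $r=1$, then $\pi^{\mathbb B}$ is spanned by maps $\varphi$ from a tower of Shimura curves to an abelian variety $A/F^+$ attached to $\pi$. Let $P_\xi(\varphi)$ be the same integral, with $\varphi(t)$ the value of $\varphi$ at the translate by $t$ of a fixed CM point.
\end{itemize}
In both cases $\pi^{\mathbb B}$ has a model over the Hecke field of $\pi$. Moreover,
\begin{equation}\label{eq:GZW}
P_\xi\neq0\iff L^{(r)}(\half,\pi_F\otimes\xi)\neq0,
\end{equation}
and by multiplicity one $P_\xi$ factors as a product of local functionals.

Let $v\mid p$. In the tree of $\mathrm{PGL}_2(F_v^+)$, the vertices fixed by $U_v^0$ form a point or an apartment. Choose a ray $x_0,x_1,\dots$ leaving this set. The group $F_v^\times$ acts transitively on the vertices at each given distance from the set. The stabiliser of $x_m$ in $U_v^0$ is $U_v^m$, and it permutes the outer neighbours of $x_m$ transitively.

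Let $\varphi_{v,m}$ be the translate to $x_m$ of a fixed spherical vector of $\pi_v$, and let $a_v$ be the Hecke eigenvalue. Then
\begin{equation}\label{eq:trace}
\sum_{u\in U_v^m/U_v^{m+1}}u\,\varphi_{v,m+1}=a_v\varphi_{v,m}-\varphi_{v,m-1}\qquad(m\geq1).
\end{equation}
If $v$ is inert, then $a_v=0$. If $v$ is split, then $X^2-a_vX+\Nm v$ has a root $\alpha_v\in\ooo^\times$ by (H2).

The next lemma is a case of \cite{GP}.
\begin{lemma}\label{lem:test}
A non-zero $\ell\in\mathrm{Hom}_{F_v^\times}(\pi_v\otimes\xi_v,\mathbb C)$ does not vanish on $\varphi_{v,n}$, where $n=n_v(\xi)$.
\end{lemma}
\begin{proof}
For $m<n$ we have $\ell(\varphi_{v,m})=0$, because $U_v^m$ fixes this vector and $\xi_v$ is non-trivial on $U_v^m$. For $m\geq n$, the Hecke relation at $x_m$ expresses a non-zero multiple of $\ell(\varphi_{v,m+1})$ in terms of the values $\ell(\varphi_{v,i})$ with $i\leq m$. So if $\ell(\varphi_{v,n})=0$, then $\ell$ kills every translate of the spherical vector. These translates span $\pi_v$.
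\end{proof}

By \eqref{eq:GZW} and Lemma \ref{lem:test}, we may choose a vector $\varphi^p$ away from $p$, rational over the Hecke field, such that
$$P_{\nu\chi^*}\Bigl(\varphi^p\otimes\bigotimes_{v\mid p}\varphi_{v,n_v(\chi^*)}\Bigr)\neq0.$$
Let $\varphi$ be the product of $\varphi^p$ and the spherical vectors at $p$. After scaling, we may assume that $\varphi$ is $\ooo$-valued if $r=0$. If $r=1$, we may assume that $\varphi$ is a morphism to $A$, invariant under the centre, which satisfies the Hecke relations at $p$ exactly.

\subsection{Theta elements}
Let $J$ be the set of primes belonging to $\tau$. Consider vectors $n=(n_v)$ with $n_v=0$ for $v\notin J$ and $n_v\geq1$ for $v\in J$, and write $e_v$ for the unit vectors. Put $\varphi_n=\varphi^p\otimes\bigotimes_v\varphi_{v,n_v}$, with one change: at each split $v\in J$, replace $\varphi_{v,m}$ by
$$\alpha_v^{-m}\bigl(\varphi_{v,m}-\alpha_v^{-1}\varphi_{v,m-1}\bigr).$$
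By \eqref{eq:trace}, the modified vectors are compatible under traces. If $\chi$ has conductor exponents $n$, the change multiplies $P_{\nu\chi}(\varphi_n)$ by a non-zero constant, since the terms $\varphi_{v,n_v-1}$ contribute nothing.

Choose an open compact subgroup $U^p$ of the prime-to-$p$ finite ideles of $F$ that fixes $\varphi^p$ and lies in $\ker\nu$. Let $\mathcal G_n$ be the quotient of the finite ideles of $F$ by $F^\times$, by the ideles of $F^+$, and by $U^p\prod_vU_v^{n_v}$. A root of unity of $F$ that is congruent to $1$ modulo $v$ is trivial. Hence the kernel of $\mathcal G_{n+e_v}\to\mathcal G_n$ is $U_v^{n_v}/U_v^{n_v+1}$ for $v\in J$. Let $\LL_n$ be the group ring over $\ooo$ of the quotient of $\Gamma$ by the images of the groups $U_v^{n_v}$.

If $r=0$, put $d=1$ and
$$\Theta_n=\sum_{t\in\mathcal G_n}\nu(t)\varphi_n(t)[t]\in\LL_n.$$

If $r=1$, let $T$ be the rank two $\ooo$-lattice obtained from the Tate module of $A$. Let $S$ be a finite set of primes containing those above $p$ and all the ramification that occurs. The CM value of $\varphi_n$ is an $\ooo$-linear combination of points defined over the class field of $\mathcal G_n$. Apply to it the Kummer map, Shapiro's lemma and the map $t\mapsto\nu(t)[t]$. This gives a class
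$$\Theta_n\in H^1(G_{F,S},T(\nu)\otimes\LL_n).$$

We now give these classes coordinates. The residual representation of $T(\nu)$ has no $G_F$-invariants, because both of its characters are ramified above $p$. At an inert prime they restrict to fundamental characters of level two. At a split prime each restricts to the cyclotomic character at one of the two factors. Thus the perfect complex $R\Gamma(G_{F,S},T(\nu)\otimes\LL)$ is represented by a map $\LL^d\to\LL^{d'}$ in degrees $1$ and $2$. Its formation commutes with base change \cite[Chapters 3 and 4]{Nek06}, so
\begin{equation}\label{eq:kernel}
H^1(G_{F,S},T(\nu)\otimes N)=\ker(N^d\to N^{d'})
\end{equation}
functorially in the finitely generated $\LL$-module $N$.

In both cases we may therefore regard $\Theta_n$ as an element of $\LL_n^d$. With Shapiro's isomorphism suitably normalised, for $\chi$ with conductor exponents $n$ we have
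\begin{equation}\label{eq:interp}
\chi(\Theta_n)\neq0\iff P_{\nu\chi}(\varphi_n)\neq0.
\end{equation}
For $r=1$ this uses the injectivity of the Kummer map.

For an inert prime $v\in J$, choose a generator $\gamma_v$ of $I_v\cong\ZZ_p$. Let $\Phi_m$ be the $p^m$th cyclotomic polynomial. The relations \eqref{eq:trace} become
\begin{align}
\Theta_{n+e_v}&=\Theta_n&&\text{in }\LL_n^d&&(v\in J\text{ split}),\label{eq:split}\\
\Theta_{n+2e_v}&=-\Phi_{n_v}(\gamma_v)\,\Theta_n&&\text{in }\LL_{n+e_v}^d&&(v\in J\text{ inert}).\label{eq:inert}
\end{align}

\subsection{Proof of Proposition \ref{prop:separate}}
For $m\geq2$, define polynomials
$$\omega_m=X^{p^{m-1}}-1=\Phi_0\cdots\Phi_{m-1},\qquad A_m=\prod_{\substack{2\leq i\leq m-2\\ i\equiv m\ (2)}}\Phi_i,\qquad B_m=\omega_m/A_m.$$
Then $A_{m+2}=A_m\Phi_m$, $\ \omega_{m+1}=A_{m+2}B_m$ and $B_{m+2}=B_m\Phi_{m+1}$.

Restrict $n$ to the vectors with $n_v\geq2$ for $v\in J$ and with the parities prescribed by $\tau$. Put $A_n=\prod A_{n_v}(\gamma_v)$, the product being over the inert primes in $J$. Let $\mathfrak B_n\subset\LL$ be the ideal generated by $\ker(\LL\to\LL_n)$ and the elements $B_{n_v}(\gamma_v)$.

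By \eqref{eq:inert} and induction on $n_v$, the vector $\Theta_n$ is divisible by $A_{n_v}(\gamma_v)$ for each inert $v\in J$. Here we use that $A_{m+2}$ divides $\omega_{m+1}$.

The ring $\LL_n$ is free over the tensor product of the group rings $\ooo[I_v/I_v^{p^{n_v-1}}]$ for $v\in J$. For inert $v$ this factor is $\ooo[X]/(\omega_{n_v})$, and the polynomials above are monic. Consequently the ideals $A_{n_v}(\gamma_v)\LL_n$ intersect in $A_n\LL_n$. Also, the annihilator of $A_n$ in $\LL_n$ and that of $A_{n+2e_v}$ in $\LL_{n+e_v}$ are both given by $\mathfrak B_n$. So we may write
$$\Theta_n=A_n\Theta_n',\qquad\Theta'_n\in(\LL/\mathfrak B_n)^d.$$
By \eqref{eq:split} and \eqref{eq:inert}, the vectors $\Theta'_n$ are compatible, up to a sign $-1$ at each inert step. By compactness there is $\mathbf L\in\LL^d$ with $\mathbf L\equiv\pm\Theta_n'\pmod{\mathfrak B_n}$ for all $n$.

Let $\chi$ have type $\tau$ and conductor exponents $n$. For inert $v\in J$, the value $\chi(\gamma_v)$ is a root of $\Phi_{n_v-1}$. Hence $\chi(\mathfrak B_n)=0$ and $\chi(A_n)\neq0$. By \eqref{eq:interp}, $\chi(\mathbf L)\neq0$ if and only if $P_{\nu\chi}(\varphi_n)\neq0$. Thus $\chi^*(\mathbf L)\neq0$ by the choice of $\varphi^p$. By \eqref{eq:GZW}, $\chi(\mathbf L)=0$ whenever the central order is at least two.

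Finally, expand the coordinates of $\mathbf L$ in a $\ZZ_p$-basis of $\ooo$. As $\ooo$ is unramified, this basis remains independent over $\QQ_p(\mu_{p^\infty})$. So $\chi(\mathbf L)=0$ if and only if $\chi$ kills all the resulting elements of $\ZZ_p[[\Gamma]]$. Take for $\mathcal L$ one of these elements that $\chi^*$ does not kill.\qed

\section{The exceptional characters}\label{sec:proofs}
\subsection{The upper bound}
\begin{thm}\label{thm:main}
Assume \textup{(H1)} and \textup{(H2)}. Every irreducible component of the closure of the set of exceptional characters has dimension at most $g/2$.
\end{thm}
\begin{proof}
It suffices to treat the set $\mathcal E_\tau$ of exceptional characters of one type $\tau$. Suppose that its closure has a component $C$ of dimension greater than $g/2$. Then $\mathcal E_\tau\cap C$ is dense in $C$. By Proposition \ref{prop:dense}, the non-exceptional characters of type $\tau$ are also dense in $C$.

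\smallskip\noindent\emph{Root number $+1$.}
Choose a non-exceptional $\chi^*\in C$ of type $\tau$, and take $\mu=\lambda$ and $\nu=1$. By Lemma \ref{lem:galois}, the product \eqref{eq:factor} does not vanish at the centre for $\chi=\chi^*$. It has order at least two for every $\chi\in\mathcal E_\tau$. Proposition \ref{prop:separate} gives $\mathcal L$ that vanishes on $\mathcal E_\tau$ but not at $\chi^*$. By Theorem \ref{thm:monsky}, $\mathcal L$ vanishes on all of $C$, which is a contradiction.

\smallskip\noindent\emph{Root number $-1$.}
Let $\nu$ be as in Lemma \ref{lem:aux}. Put $\mu=\lambda\nu^{-1}$ and $\lambda'=\lambda\nu^{-2}$. Both characters satisfy (H1) and (H2), and \eqref{eq:factor} reads
$$L(s,\pi_F\otimes\nu\chi)=L(s,\lambda\chi)\,L(s,\lambda'\chi^{-1}).$$
For $\chi$ of type $\tau$, the second factor has root number $+1$. By the case already proved, the $\chi$ of type $\tau$ for which this factor vanishes at the centre lie in a closed set of dimension at most $g/2$.

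We may therefore choose $\chi^*\in C$ of type $\tau$ that lies outside this set and is not exceptional for $\lambda$. The product has a simple zero for $\chi^*$, and it has order at least two on $\mathcal E_\tau$. Proposition \ref{prop:separate} and Theorem \ref{thm:monsky} give the same contradiction as before.
\end{proof}

Counting the elements of order dividing $p^n$ on each flat completes the proof of Theorem A.

\subsection{Sharpness}
\begin{thm}\label{thm:sharp}
Let $E/\QQ$ have CM by an order in $K$, and let $p$ be an odd prime of good reduction that is inert in $K$. For every even $g$ there is a totally real field $F^+$ of degree $g$, with $p$ totally split, such that $\Gh[p^n]$ contains $\gg p^{gn/2}$ exceptional characters for $E/F^+$ when $n$ is large.
\end{thm}
\begin{proof}
Choose a totally real field $F_0^+$ of degree $g/2$ in which $p$ splits completely. Choose a totally real quadratic extension $F^+/F_0^+$ in which all primes above $p$ and all primes of bad reduction split. Put $F_0=F_0^+K$, and let $\Gamma_0$ be its anticyclotomic Galois group.

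Let $\psi_0$ and $\psi_0'$ be the characters of $E/F_0^+$ and of its quadratic twist by $F^+/F_0^+$. The twisting character is trivial at the real places and at the bad primes, so $W(\psi_0')=W(\psi_0)$. Composition with the norm embeds $\Gh_0$ into $\Gh$ as a flat of dimension $g/2$. For $\chi=\chi_0\circ\Nm_{F/F_0}$ we have
$$L(s,\psi\chi)=L(s,\psi_0\chi_0)\,L(s,\psi_0'\chi_0).$$
By Lemma \ref{lem:root}, both factors have root number $W(\psi_0)\prod_{v\mid p}(-1)^{n_v(\chi_0)}$.

Restriction from $\Gh_0$ to the product of the duals of the inertia groups is surjective with finite kernel. So, for large $n$, every pattern of parities occurs for $\gg p^{gn/2}$ characters $\chi_0\in\Gh_0[p^n]$. In particular, the common root number is $-1$ for $\gg p^{gn/2}$ of them. For these characters both factors vanish at the centre, and $\chi$ is exceptional.
\end{proof}

\section{Applications to CM elliptic curves}\label{sec:applications}
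We use the following form of the Gross--Zagier--Kolyvagin theorem.

\begin{thm}\label{thm:GZK}
Let $\mu$ be a self-dual character. Suppose that $g$ is odd, or that $\theta(\mu)$ is supercuspidal at some finite prime. Let $A/F^+$ be the simple abelian variety attached to $\theta(\mu)$. If $r=\mathrm{ord}_{s=1/2}L(s,\mu)\leq1$, then $\mathrm{rank}\,A(F^+)=r\dim A$ and $\Sha(A/F^+)$ is finite.
\end{thm}

This combines three published results. Under the stated condition, \cite{FH} supplies a CM extension $F'\neq F$ of $F^+$ over which the $L$-function of $\theta(\mu)$ has a simple zero. By \cite[Theorem 1.2]{YZZ}, a Heegner point in $A(F')$ has infinite order. Since $A$ does not acquire CM over $F'$, the main theorem of \cite{Nek07} shows that $A(F')$ has rank one over $\mathrm{End}(A)$ and that $\Sha(A/F')$ is finite. As usual, the action of $\mathrm{Gal}(F'/F^+)$ on the Heegner point is given by the root number of $\theta(\mu)$.

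\begin{thm}\label{thm:rank}
Under the hypotheses of Theorem \textup{C}, the rank of $E(F_n)$ and the corank of $\Sha(E/F_n)[p^\infty]$ satisfy the formulas stated there.
\end{thm}
\begin{proof}
Up to isogeny, $\mathrm{Res}_{F_n/F}E$ is a product of abelian varieties $E_{[\chi]}$, indexed by the Galois orbits $[\chi]$ in $\Gh[p^n]$. The dimension of $E_{[\chi]}$ is $\#[\chi]$. All characters in an orbit have the same type, and hence the same root number.

Suppose that an orbit contains a non-exceptional character $\chi$ that is ramified above $p$. Then Theorem \ref{thm:GZK} applies to $\mu=\psi\chi$. Indeed, either $g$ is odd, or $\chi$ is ramified at an inert prime, where $\theta(\psi\chi)$ is then supercuspidal.

The variety $A$ is isogenous to its twist by $\eta$. Hence $\mathrm{rank}\,A(F)=2r\dim A$, and $\Sha(A/F)[p^\infty]$ is finite. The Tate modules of $A_{/F}$ and of $E_{[\chi]}$ are both sums of the conjugates of $\psi\chi$. By Faltings' theorem, suitable powers of these two varieties are isogenous. Therefore
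$$\mathrm{rank}\,E_{[\chi]}(F)=\bigl(1-W(\psi\chi)\bigr)\,\#[\chi],$$
and $\Sha(E_{[\chi]}/F)[p^\infty]$ is finite.

Only finitely many characters of $\Gamma$ are unramified. By Theorem \ref{thm:main}, the remaining orbits thus contain $O(p^{\lfloor g/2\rfloor n})$ characters in total. Apply \eqref{eq:kernel} to the Tate module of $E$. It shows that the dimension of $H^1(G_{F,S},V_p(E)\otimes\chi)$ is bounded independently of $\chi$. So the remaining orbits contribute $O(p^{\lfloor g/2\rfloor n})$ to the corank of the Selmer group. This proves both asymptotic formulas.

Finally, suppose that $p$ is inert in $K$ and does not divide the class number of $F$. Then $\Gamma=\prod_vI_v$, with $g$ factors isomorphic to $\ZZ_p$. By Lemma \ref{lem:root},
\begin{align*}
\sum_{\chi\in\Gh[p^n]}W(\psi\chi)&=W(\psi)\Bigl(1+\sum_{i=1}^n(-1)^{i+1}(p-1)p^{i-1}\Bigr)^g\\
&=W(\psi)\left(\frac{2p-(p-1)(-p)^n}{p+1}\right)^g.\qedhere
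\end{align*}
\end{proof}

\end{document}
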